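# THE KISELEV–LAST–SIMON CONJECTURE AND THE MATRIX SCHRÖDINGER OPERATOR ON THE HALF LINE

Claude

*Autonomous unpublished manuscript*

**Abstract:** The half-line matrix Schrödinger operator with a bounded background potential and an arbitrary selfadjoint boundary condition is perturbed by a square-integrable potential. Kiselev, Last, and Simon conjectured that such a perturbation preserves the absolutely continuous spectrum. The conjecture is disproved: a perturbation bounded by $h(x)/(1+x)$, with $h$ tending to infinity arbitrarily slowly, can remove all of that spectrum. The conjecture is then proved for reflectionless backgrounds whose gap lengths are locally summable to the power $2/3$, and this exponent is shown to be optimal. The positive result covers small analytic quasi-periodic potentials and, on the lattice, the subcritical almost Mathieu operator, both with Diophantine frequencies.

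## 1. INTRODUCTION

We study the matrix Schrödinger equation
$$-\psi''+[U(x)+V(x)]\,\psi=z\psi,\qquad x\in\mathbf R^+:=(0,+\infty),\tag{1.1}$$
in which both potentials are selfadjoint $n\times n$ matrix-valued functions. The background $U$ is bounded and is defined on the whole line. The perturbation $V$ belongs to $L^2(\mathbf R^+)$. At the origin we allow any selfadjoint boundary condition, written as in [1] in the form
$$-B^\dagger\psi(0)+A^\dagger\psi'(0)=0,\qquad A^\dagger B=B^\dagger A,\qquad A^\dagger A+B^\dagger B>0.\tag{1.2}$$

Let $H_{U+V}$ be the resulting operator. Let $\Sigma_{ac}(U+V)$ be the essential support of its absolutely continuous (a.c.) spectrum, a set defined up to measure zero. We write $\sigma$ for the spectrum of $-d^2/dx^2+U$ on the whole line, and we call the bounded components of $\mathbf R\setminus\sigma$ the gaps. One may think of $n$ quantum wires joined at a vertex, with $\Sigma_{ac}$ the set of energies at which scattering states exist.

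Aktosun, Klaus, and Weder [1] took $U=0$ and $V$ integrable with a first moment. They determined the scattering matrix at zero energy, the only threshold of that problem, and the direct and inverse theory resting on their analysis is presented in [2]. Any such theory raises the question of how slowly $V$ may decay before the scattering states disappear, that is, before the equality
$$\Sigma_{ac}(U+V)=\Sigma_{ac}(U)\tag{1.3}$$
fails.

For $V\in L^1$, (1.3) holds for every $U$ by trace-class scattering theory. For $n=1$ and $U=0$, following work of Christ and Kiselev [7] and of Remling [22], Deift and Killip [10] proved (1.3) for all $V\in L^2$. No larger exponent is possible [15]. Killip [14] extended the $L^2$ theorem to periodic $U$. Kiselev, Last, and Simon [16] conjectured that (1.3) holds for every background and every square-integrable $V$. Breuer and Last [6] discuss the conjecture on the lattice and prove a version for random perturbations. Last [18] showed that (1.3) can fail for decaying $V$ of bounded variation. Simon's multidimensional $L^2$ conjecture, recently disproved by Becker and Yang [3], is a different problem, since it concerns the free Laplacian in dimension at least two.

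Our goal is to settle the conjecture and to find what replaces it. The answer depends on how the thresholds of the background, namely the endpoints of its gaps, accumulate.

(a) **The conjecture is false.** Given any $h(x)\to+\infty$, there are an almost periodic $U$ with a.c. spectrum and a $V$ with $\|V(x)\|\le h(x)/(1+x)$ such that $H_{U+V}$ has no a.c. spectrum (Theorem 5.4). Hence no $L^p$ with $p>1$ can replace $L^1$ for general backgrounds.

(b) **It is true under a condition on the gaps.** If $U$ is reflectionless on $\sigma$ and the gaps $\gamma$ in each bounded interval satisfy $\sum|\gamma|^{2/3}<+\infty$, then (1.3) holds for all $V\in L^2$, with multiplicity (Corollary 4.2).

(c) **The exponent is optimal.** Statement (b) fails if $2/3$ is replaced by any larger number (Theorem 5.4).

We know of no earlier counterexample. Nor do we know of an earlier proof of (1.3), for all $V\in L^2$, for a background with Cantor spectrum. We do not decide whether $V=O(1/x)$ suffices for every background, and we do not claim that the condition in (b) is necessary.

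The proof of (b) rests on a sum rule, as in [10,14], but the rule is used as an inequality at nonreal energies that stay away from the gaps. The comparison of Weyl functions by harmonic measure is in the spirit of Breimesser and Pearson [5] and Remling [23]. For (a) we slide small gaps of the background across the spectrum, an idea for which we credit Last [18]. This creates barriers of the kind studied by Simon and Spencer [25]. The new point is that the barriers can be short enough to have very small $L^2$ norm.

The plan is the following. Section 2 collects the properties of the Weyl matrices. Section 3 contains the sum-rule inequality, and Section 4 derives the preservation of a.c. spectrum from it. Section 5 gives the counterexamples. Section 6 treats the lattice, where the counterexample is fully explicit. Section 7 contains examples.

## 2. PRELIMINARIES

In this section we introduce the Weyl matrices of (1.1) and estimate them for reflectionless backgrounds.

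We write $z=E+i\eta$ with $\eta>0$. For a matrix $M$ we put $\operatorname{Re}M=(M+M^\dagger)/2$ and $\operatorname{Im}M=(M-M^\dagger)/(2i)$, and $\|M\|$ is the operator norm. The Lebesgue measure of a set $S$ is $|S|$. Positive constants $c$ and $C$ may change from line to line.

Let $u_\pm(x,z)$ be $n\times n$ solutions of $-u''+Uu=zu$ whose columns span the solutions that are square integrable at $\pm\infty$. Define
$$m:=u_+'u_+^{-1},\qquad l:=-u_-'u_-^{-1},\qquad \mu:=\operatorname{Im}m.$$
For $x\ge0$, let $\tilde m$ and $\tilde\mu$ be the analogs of $m$ and $\mu$ for the potential $U+V$. The matrices $m,l,\tilde m$ are Herglotz in $z$: they are analytic and have positive definite imaginary parts. They satisfy
$$m'=U-z-m^2,\qquad \tilde m'=U+V-z-\tilde m^2.\tag{2.1}$$

If $\psi$ is the decaying solution for the potential $U$ with $\psi(x)=\xi$, then $\xi^\dagger\mu\,\xi=\eta\int_x^\infty|\psi|^2$. For bounded $z$, every solution obeys
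$$|\psi(x)|^2+|\psi'(x)|^2\le C\int_x^{x+1}|\psi|^2.\tag{2.2}$$
Hence, uniformly in $x$ and for bounded $z$,
$$\mu(x,z)\ge c\,\eta,\qquad \|m(x,z)\|\le C/\eta.\tag{2.3}$$

We use the following standard facts, valid for $V$ square integrable or bounded. A Herglotz matrix has finite boundary values a.e. on $\mathbf R$, and with our strict positivity they are invertible a.e. The a.c. multiplicity of $H_{U+V}$ at a.e. $E$ equals the rank of $\tilde\mu(0,E+i0)$; see [13]. It does not depend on (1.2), because changing the boundary condition changes the resolvent by finite rank. Finally, if $V\in L^2$ or $V\to0$ at infinity, the essential spectrum of $H_{U+V}$ lies in $\sigma$.

We call $U$ *reflectionless* on a Borel set $S\subset\mathbf R$ if for every $x$
$$l(x,E+i0)=-m(x,E+i0)^\dagger\quad\text{for a.e. }E\in S.\tag{2.4}$$
Then $m+l=2i\mu$ a.e. on $S$, so $H_U$ has a.c. multiplicity $n$ there. We denote the harmonic measure of the complement of $S$ by
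$$\omega(z):=\frac1\pi\int_{\mathbf R\setminus S}\frac{\eta\,dt}{(t-E)^2+\eta^2}.$$

**Proposition 2.1** *Let $U$ be reflectionless on $S$, and put $\nu:=\mu^{-1/2}(l+m^\dagger)\mu^{-1/2}$. For all $x$ and $z$,*
$$\|\mu^{-1/2}(\partial_zm)\mu^{-1/2}\|\le C\,\omega(z)/\eta,\tag{2.5}$$
*with an absolute constant $C$. If $\omega(z)\le1/4$, then also*
$$\|\nu(x,z)\|\le8\,\omega(z).\tag{2.6}$$

PROOF: Fix $x$ and $z$, and let $\mu=\mu(x,z)$. For $\zeta$ in the upper half plane define the Herglotz matrices
$$M(\zeta):=\mu^{-1/2}[m(x,\zeta)-\operatorname{Re}m(x,z)]\mu^{-1/2},\qquad N(\zeta):=\mu^{-1/2}[l(x,\zeta)+\operatorname{Re}m(x,z)]\mu^{-1/2}.$$
Their Cayley transforms $a:=(M-i)(M+i)^{-1}$ and $b:=(N-i)(N+i)^{-1}$ are analytic contractions. By (2.4), $N=-M^\dagger$ a.e. on $S$, and so $b=a^\dagger$ there. The function $a-b^\dagger$ is therefore harmonic, bounded by $2$, and zero a.e. on $S$. Its Poisson representation gives
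$$\|a(\zeta)-b(\zeta)^\dagger\|\le2\,\omega(\zeta).\tag{2.7}$$

We have $M(z)=i$, so $a(z)=0$ and $\|b(z)\|\le2\omega(z)$. Since $\nu=N(z)-i=2i\,b(z)[I-b(z)]^{-1}$, we get (2.6).

By Harnack's inequality, the right side of (2.7) is at most $6\omega(z)$ on the disk $|\zeta-z|\le\eta/2$. The derivative $\partial_\zeta(a-b^\dagger)$ at $\zeta=z$ equals $\partial_\zeta M(z)/(2i)$. The interior gradient estimate for harmonic functions now yields (2.5). ∎

The condition that we need on $S$ near a given energy $E$ is
$$|(E-t,E+t)\setminus S|=O(t^{3/2}),\qquad t\to0^+.\tag{2.8}$$

**Proposition 2.2** *If (2.8) holds, then $\omega(E+i\eta)=O(\eta^{1/2})$ as $\eta\to0^+$. If $S$ is closed and the bounded components $\gamma$ of its complement satisfy*
$$\sum_{\gamma\subset[-R,R]}|\gamma|^{2/3}<+\infty\quad\text{for every }R,\tag{2.9}$$
*then (2.8) holds at a.e. $E\in S$.*

PROOF: The bound (2.8) extends to all $t>0$ with a larger constant. Splitting the Poisson integral into dyadic pieces gives
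$$\omega(E+i\eta)\le C\sum_{j\ge0}\eta\,(2^j\eta)^{-2}(2^j\eta)^{3/2}\le C\eta^{1/2}.$$

For the second claim, let $\beta$ be the measure placing mass $|\gamma|^{2/3}$ at each endpoint of each $\gamma$. It is locally finite, so $\beta((E-t,E+t))=O(t)$ at a.e. $E$. Take such an $E\in S$ that is not the minimum or maximum of $S$. For small $t$, the set in (2.8) is covered by components having an endpoint in $(E-t,E+t)$. Their total length satisfies $\sum|\gamma|\le(\sum|\gamma|^{2/3})^{3/2}=O(t^{3/2})$. ∎

## 3. A SUM RULE AT NONREAL ENERGIES

Here we measure the distance between $\tilde m$ and $m$ and bound it by a harmonic function. For $x\ge0$ define
$$\tilde M:=\mu^{-1/2}(\tilde m-\operatorname{Re}m)\mu^{-1/2},\qquad X:=(\tilde M+i)^{-1},\qquad s:=(\tilde M-i)X=I-2iX,$$
$$W:=\mu^{-1/2}V\mu^{-1/2},\qquad \Phi:=-\log\det(I-ss^\dagger).$$
Then $\|X\|\le1$, $\|s\|<1$, and $\Phi\ge0$. A direct computation gives
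$$\operatorname{Im}\tilde M=(I-s)^{-1}(I-ss^\dagger)(I-s^\dagger)^{-1},\tag{3.1}$$
and hence
$$\Phi=\log\frac{|\det(\tilde m-m^\dagger)|^2}{4^n\,\det\mu\,\det\tilde\mu}.\tag{3.2}$$
Because $|\det(\tilde M+i)|\ge1$, it follows that
$$\log\det\tilde\mu\ge\log\det\mu-n\log4-\Phi.\tag{3.3}$$

**Proposition 3.1** *If $V\in L^2(\mathbf R^+)$ has bounded support, then*
$$\Phi(0,z)+\eta\int_0^\infty\operatorname{tr}(\mu^{-1}s^\dagger s)\,dx\le\int_0^\infty\operatorname{Im}\operatorname{tr}(Ws)\,dx.\tag{3.4}$$

PROOF: From (2.1) we obtain
$$(\tilde m-m^\dagger)'=V-2i\eta-(\tilde m-m^\dagger)\tilde m-m^\dagger(\tilde m-m^\dagger),$$
and therefore
$$[\log\det(\tilde m-m^\dagger)]'=\operatorname{tr}[(\tilde m-m^\dagger)^{-1}(V-2i\eta)]-\operatorname{tr}\tilde m-\operatorname{tr}m^\dagger.$$
In the same way, $(\log\det\mu)'=-\eta\operatorname{tr}\mu^{-1}-2\operatorname{Re}\operatorname{tr}m$, and likewise for $\tilde\mu$. We insert these in (3.2) and use $(\tilde m-m^\dagger)^{-1}=\mu^{-1/2}X\mu^{-1/2}$. The terms $\operatorname{Re}\operatorname{tr}m$ and $\operatorname{Re}\operatorname{tr}\tilde m$ cancel, leaving
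$$\Phi'=2\operatorname{Re}\operatorname{tr}(WX)+\eta\operatorname{tr}\big(\mu^{-1}\big[(\operatorname{Im}\tilde M)^{-1}+I+4\operatorname{Im}X\big]\big).$$

Since $X=(I-s)/(2i)$ and $W$ is selfadjoint, the first term is $-\operatorname{Im}\operatorname{tr}(Ws)$. Also $4\operatorname{Im}X=s+s^\dagger-2I$, while (3.1) gives $(\operatorname{Im}\tilde M)^{-1}\ge(I-s^\dagger)(I-s)$. The matrix in square brackets is thus at least $s^\dagger s$. Beyond the support of $V$ we have $\tilde m=m$ and $\Phi=0$, so integration in $x$ gives (3.4). ∎

The right side of (3.4) is not harmonic in $z$, because it involves $m^\dagger$. Replacing $-m^\dagger$ by the analytic matrix $l$ leads to the harmonic function
$$F(z):=2\operatorname{Re}\int_0^\infty\operatorname{tr}\big(V\,[(m+l)^{-1}-(\tilde m+l)^{-1}]\big)\,dx.\tag{3.5}$$
We now estimate the error made in this replacement.

Fix $K\ge1$, and fix $\delta>0$ with $3K\delta^{1/2}\le1/16$. Let $\mathcal E\subset\mathbf R$ be a nonempty compact set of diameter at most $\delta/2$ such that
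$$\omega(E+i\eta)\le K\eta^{1/2},\qquad E\in\mathcal E,\quad0<\eta\le1.\tag{3.6}$$
Define
$$\Omega:=\{E+i\eta:\ \operatorname{dist}(E,\mathcal E)<\eta<\delta\}.$$
This is a Jordan domain with rectifiable boundary. Comparing Poisson kernels, we get $\omega(z)\le3K\eta^{1/2}\le1/16$ on $\Omega$.

**Proposition 3.2** *Let $U$ be reflectionless on $S$. There are constants $c,C$, independent of $V$, such that $c\le\mu(x,z)\le C$ for all $x$ and all $z\in\Omega$. Moreover, for every $V\in L^2(\mathbf R^+)$ of bounded support,*
$$\Phi(0,z)\le F(z)+C\|V\|_2^2,\qquad |F(z)|\le C\|V\|_2^2/\eta,\qquad z\in\Omega.\tag{3.7}$$

PROOF: The vertical segment from $z\in\Omega$ up to height $\delta$ stays in $\Omega$. Along it, (2.5) gives $|\partial_\eta\log(\xi^\dagger\mu\,\xi)|\le C\eta^{-1/2}$ for each $\xi\ne0$. This bound is integrable, so (2.3) at height $\delta$ yields $c\le\mu\le C$.

Next we observe that
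$$m+l=\mu^{1/2}(2i+\nu)\mu^{1/2},\qquad \tilde m+l=\mu^{1/2}(\tilde M+i+\nu)\mu^{1/2}.$$
The trace in (3.5) therefore equals $\operatorname{tr}(WR)$, where
$$R=(2i+\nu)^{-1}(\tilde M-i)(\tilde M+i+\nu)^{-1}=(2i+\nu)^{-1}\,s\,(I+\nu X)^{-1}.$$
By (2.6) we have $\|\nu\|\le8\omega\le1/2$, and so $\|R-s/(2i)\|\le C\omega\|s\|$. Since $2\operatorname{Re}\operatorname{tr}[Ws/(2i)]=\operatorname{Im}\operatorname{tr}(Ws)$, this gives
$$\Big|F(z)-\int_0^\infty\operatorname{Im}\operatorname{tr}(Ws)\,dx\Big|\le C\,\omega(z)\,\|V\|_2\|s\|_2,\tag{3.8}$$
where the $L^2$ norms are taken in $x$.

Combining (3.4) and (3.8), we find
$$\Phi(0,z)\le F(z)+C\omega\|V\|_2\|s\|_2-c\eta\|s\|_2^2\le F(z)+C\,\frac{\omega(z)^2}{\eta}\,\|V\|_2^2.$$
As $\omega^2/\eta\le9K^2$ on $\Omega$, this is the first inequality in (3.7). Finally, (3.4) and $\Phi\ge0$ imply $\|s\|_2\le C\|V\|_2/\eta$, and (3.8) then gives the second inequality. ∎

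## 4. PRESERVATION OF THE ABSOLUTELY CONTINUOUS SPECTRUM

We now remove the restriction on the support of $V$ and pass to real energies.

**Theorem 4.1** *Let $U$ be bounded, selfadjoint, and reflectionless on $S$, and let $V\in L^2(\mathbf R^+)$ be selfadjoint. For every boundary condition (1.2), the a.c. spectrum of $H_{U+V}$ has multiplicity $n$ at almost every $E$ satisfying (2.8).*

PROOF: For each integer $K$, the set of $E$ obeying the inequality in (3.6) for all $0<\eta\le1$ is closed. By Proposition 2.2, the energies satisfying (2.8) are covered by countably many sets $\mathcal E$ of the kind used in Section 3. It suffices to treat one of them.

Let $V_j$ be the restriction of $V$ to $(0,j)$, with corresponding quantities $\tilde m_j$, $\Phi_j$, and $F_j$. By (3.7), the harmonic functions $p_j:=F_j+C\|V\|_2^2$ satisfy
$$0\le\Phi_j(0,z)\le p_j(z)\le C\|V\|_2^2/\eta,\qquad z\in\Omega.$$
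A subsequence therefore converges locally uniformly to a nonnegative harmonic function $p$ on $\Omega$. Since $V_j\to V$ in $L^2$, we have $\tilde m_j(0,z)\to\tilde m(0,z)$. Thus $\Phi(0,z)\le p(z)$ for the full perturbation. From (3.3) and $\mu\ge c$ we get
$$\log\det\tilde\mu(0,z)\ge-C-p(z),\qquad z\in\Omega.\tag{4.1}$$

A nonnegative harmonic function on a Jordan domain with rectifiable boundary has finite nontangential limits a.e. with respect to arc length. This is Fatou's theorem combined with that of F. and M. Riesz; see [12]. The set $\mathcal E$ lies on $\partial\Omega$, and the vertical approach to its points is nontangential. Hence $p(E+i\eta)$ stays bounded as $\eta\to0^+$ for a.e. $E\in\mathcal E$. By (4.1), $\tilde\mu(0,E+i0)$ has rank $n$ for a.e. such $E$. ∎

**Corollary 4.2** *Let $U$ be bounded, selfadjoint, and reflectionless on $\sigma$, and assume that its gaps satisfy (2.9). For every selfadjoint $V\in L^2(\mathbf R^+)$ and every boundary condition (1.2), the a.c. part of $H_{U+V}$ is unitarily equivalent to multiplication by $E$ on $L^2(\sigma;\mathbf C^n)$. In particular, (1.3) holds.*

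PROOF: Proposition 2.2 and Theorem 4.1 give multiplicity $n$ a.e. on $\sigma$. There is no essential spectrum outside $\sigma$. ∎

## 5. DESTRUCTION OF THE ABSOLUTELY CONTINUOUS SPECTRUM

In this section we show that small, closely spaced gaps allow a weak perturbation to block the flux at almost every energy. For a matrix solution $\Psi$ we put
$$\mathcal N:=\operatorname{tr}(\Psi^\dagger\Psi+\Psi'^\dagger\Psi').$$
The first proposition is a form of the eigenfunction bounds of Last and Simon [19].

**Proposition 5.1** *Let $V$ be bounded and let $\Lambda>0$. For a.e. $E\in[-\Lambda,\Lambda]$ there is an $n\times n$ solution $\Psi(x,E)$ of (1.1) with the following properties. The flux $\tau(E):=\operatorname{Im}\operatorname{tr}(\Psi^\dagger\Psi')$ is independent of $x$, and it vanishes only if $\tilde\mu(0,E+i0)=0$. Furthermore,*
$$0\le\tau(E)\le\mathcal N(x,E),\qquad \sup_{x\ge0}\int_{-\Lambda}^{\Lambda}\mathcal N(x,E)\,dE<+\infty.\tag{5.1}$$

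PROOF: Extend $U+V$ to $x<0$ by the constant $-(\Lambda+1)I$. Let $G(x,y;z)$ be the Green's function of the resulting operator on the line. Put $k:=(z+\Lambda+1)^{1/2}$, so that $\operatorname{Re}k\ge1$ for $|E|\le\Lambda$. Define $\Psi(x,z):=G(x,0;z)$ for $x\ge0$. Its initial values are
$$\Psi(0,z)=-[\tilde m(0,z)+ik]^{-1},\qquad \Psi'(0,z)=\tilde m(0,z)\,\Psi(0,z).$$
They have limits as $\eta\to0^+$ for a.e. $E$, and $\Psi(0,E)$ is invertible. For real $E$ the flux is constant in $x$. At $x=0$ it equals $\operatorname{tr}[\Psi^\dagger\tilde\mu\,\Psi]$, which gives the claims about $\tau$.

For $y\le0\le x$ we have $G(x,y;z)=\Psi(x,z)e^{-iky}$. The resolvent identity and $\eta=2\operatorname{Re}k\operatorname{Im}k$ give
$$\operatorname{Im}G(x,x;z)=\eta\int_{\mathbf R}G(x,y;z)\,G(x,y;z)^\dagger\,dy\ge(\operatorname{Re}k)\,\Psi\Psi^\dagger.$$
The function $G(x,x;\cdot)$ is Herglotz, so for $\eta\le1$
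$$\int_{-\Lambda}^{\Lambda}\operatorname{tr}\operatorname{Im}G(x,x;E+i\eta)\,dE\le C\operatorname{tr}\operatorname{Im}G(x,x;i+i\eta).$$
The right side is bounded uniformly in $x$ because the potential is bounded. Fatou's lemma now bounds $\int\operatorname{tr}(\Psi^\dagger\Psi)\,dE$ uniformly in $x$. The estimate (2.2), applied to $U+V$, does the same for $\Psi'$. ∎

Next we need a Combes–Thomas estimate [8] whose constants do not deteriorate as the gap closes.

**Proposition 5.2** *Suppose that $0<g\le1$, $|\lambda|\le\Lambda+2$, and $\operatorname{dist}(\lambda,\sigma)\ge g/4$. Let $\Psi$ solve $-\Psi''+U\Psi=\lambda\Psi$ on an interval $I$ of length $\kappa/g$. Then*
$$\inf_I\mathcal N\le\frac{2}{(e^{c\kappa}-1)^2}\,\frac1{|I|}\int_I\mathcal N\,dx,\tag{5.2}$$
*where $c>0$ depends only on $\Lambda$ and $\|U\|_\infty$.*

PROOF: For $\theta>0$ let $\chi(x):=e^{\theta\operatorname{dist}(x,\partial I)}-1$ on $I$, and let $\chi:=0$ elsewhere. Then $|\chi'|=\theta(\chi+1)$ a.e. on $I$. In the sense of distributions,
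$$(-d^2/dx^2+U-\lambda)(\chi\Psi)=-(\chi'\Psi)'-\chi'\Psi'.$$
By the spectral theorem, the whole-line resolvent at $\lambda$ maps $H^{-1}$ to $H^1$ with norm at most $C/g$. Using also $\chi\Psi'=(\chi\Psi)'-\chi'\Psi$, we obtain
$$\int_I\chi^2\mathcal N\le\frac{C\theta^2}{g^2}\int_I(\chi+1)^2\mathcal N.$$
Choose $\theta=4cg$ with $c$ so small that the factor on the right is at most $1/4$. Since $(\chi+1)^2\le2\chi^2+2$, it follows that $\int_I\chi^2\mathcal N\le\int_I\mathcal N$. On the middle half of $I$ we have $\chi\ge e^{c\kappa}-1$, and (5.2) follows. ∎

The following criterion involves the background only through its spectrum.

**Theorem 5.3** *Let $U$ be bounded and selfadjoint. Let $0<g_j<d_j\le1$ satisfy $d_j\to0$ and $\varepsilon_j:=g_j/d_j\to0$. Assume that every point of $\sigma\cap[-j,j]$ lies within $d_j$ of the midpoint of an open interval of length $g_j$ that is disjoint from $\sigma$. Put*
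$$\kappa_j:=\log^2(1/\varepsilon_j),\qquad Y_j:=9\kappa_j/(\varepsilon_j^2d_j),$$
*and let $I_j\subset\mathbf R^+$ be any disjoint intervals of lengths $Y_j$. Then there is a real scalar step function $V$, vanishing outside the $I_j$, with*
$$|V|\le2d_j\ \text{ on }I_j,\qquad \|V\|_2^2\le36\sum_j\kappa_jd_j/\varepsilon_j^2,\tag{5.3}$$
*such that $H_{U+V}$ has no a.c. spectrum for any boundary condition (1.2).*

PROOF: Let $\mathcal V_j$ be the set of integer multiples of $g_j/2$ in $[-2d_j,2d_j]$. It has at most $9/\varepsilon_j$ elements. Hence $I_j$ contains disjoint intervals $I_{j,v}$, $v\in\mathcal V_j$, each of length $\kappa_j/g_j$. Set $V=v$ on $I_{j,v}$ and $V=0$ elsewhere. Then (5.3) holds, and $V\to0$ at infinity.

Fix $\Lambda$ and let $j\ge\Lambda$. By assumption, the sets
$$\mathcal E_{j,v}:=\{E\in[-\Lambda,\Lambda]:\ \operatorname{dist}(E-v,\sigma)\ge g_j/4\},\qquad v\in\mathcal V_j,$$
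cover $\sigma\cap[-\Lambda,\Lambda]$. For $E\in\mathcal E_{j,v}$, we apply Proposition 5.2 on $I_{j,v}$, with $\lambda=E-v$, to the solution from Proposition 5.1. Integrating in $E$ and using (5.1), we get
$$\int_{\mathcal E_{j,v}}\tau\,dE\le C(e^{c\kappa_j}-1)^{-2},$$
with $c$ and $C$ independent of $j$ and $v$. Summation over $v$ gives
$$\int_{\sigma\cap[-\Lambda,\Lambda]}\tau\,dE\le\frac{9C}{\varepsilon_j\,(e^{c\kappa_j}-1)^2}.$$
The right side tends to zero as $j\to\infty$. Thus $\tilde\mu(0,E+i0)=0$ a.e. on $\sigma$. Since there is no essential spectrum outside $\sigma$, the proof is complete. ∎

To obtain backgrounds we use a theorem of Sodin and Yuditskii [26]. Let $S$ be $[0,+\infty)$ with a family of open gaps of finite total length removed. Assume that $S$ is *homogeneous*, meaning that $|S\cap(E-t,E+t)|\ge ct$ for all $E\in S$ and $t>0$. Then there is a real, uniformly almost periodic potential that has spectrum $S$ on the line and is reflectionless on $S$.

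**Theorem 5.4** *For each $n$ and each boundary condition (1.2), there are scalar potentials $U$ and $V$ with the following properties. The background $U$ is almost periodic and reflectionless on $\sigma$, the set $[0,+\infty)\setminus\sigma$ has finite measure, and $H_U$ has a.c. multiplicity $n$ a.e. on $\sigma$. The perturbation $V$ belongs to $L^2(\mathbf R^+)$, and $H_{U+V}$ has no a.c. spectrum. Moreover, either one of the following can be arranged:*

(a) *$|V(x)|\le h(x)/(1+x)$, where $h$ is any prescribed positive function tending to $+\infty$.*

(b) *The gaps of $U$ satisfy $\sum_\gamma|\gamma|^q<+\infty$ for every $q>2/3$.*

PROOF: Let $\varepsilon_j\le4^{-j}$ and $d_j\le1$ be powers of $2$. Put $g_j:=\varepsilon_jd_j$, and assume that $d_{j+1}\le g_j/16$. Call the intervals $[rd_j,(r+1)d_j]$, with $r$ an integer, the cells of level $j$.

Start from $S_0:=[0,+\infty)$. To obtain $S_j$, remove the concentric open interval of length $g_j$ from every cell of level $j$ contained in $S_{j-1}\cap[0,j]$. Each $S_j$ is a union of cells of level $j+1$, and its components have length at least $d_j/4$. Let $S:=\bigcap_jS_j$. The total length of its gaps is at most $\sum_jj\varepsilon_j<+\infty$.

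We check that $S$ is homogeneous. Given $E\in S$ and $t>0$, choose $j\ge0$ with $4d_{j+1}\le t<4d_j$, where $d_0:=+\infty$. The set $S_j\cap(E-t,E+t)$ contains an interval of length at least
$$\min\{t,d_j/4\}\ge\max\{t/16,\,4d_{j+1}\}.$$
At least half of this interval is filled by whole cells of level $j+1$. Each such cell later loses a fraction at most $\sum_i\varepsilon_i\le1/2$ of its length. Hence $|S\cap(E-t,E+t)|\ge t/64$.

Let $U$ be the potential supplied by [26], multiplied by the identity matrix. It has the stated properties with $\sigma=S$, and it satisfies the hypothesis of Theorem 5.3. We apply that theorem with $I_j:=[Y_j,2Y_j)$. These intervals are disjoint if $Y_{j+1}\ge2Y_j$. It remains to choose the parameters.

For (a) we may assume that $h(x)\le\log(e+x)$, so that the required bound implies $V\in L^p$ for every $p>1$. Take $\varepsilon_j=4^{-j}$. On $I_j$ we have
$$(1+x)|V(x)|\le6Y_jd_j=54\kappa_j/\varepsilon_j^2,$$
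and the right side does not depend on $d_j$. We choose the $d_j$ successively so small that $d_j\le g_{j-1}/16$, that $Y_j\ge2Y_{j-1}$, and that $h(x)\ge54\kappa_j/\varepsilon_j^2$ for $x\ge Y_j$.

For (b) take $\varepsilon_j=2^{-16^j}$ and $d_j=\varepsilon_j^2\,2^{-4^j}$. The conditions on $d_{j+1}$ and $Y_{j+1}$ hold, and (5.3) gives $\|V\|_2^2\le36\sum_j256^j\,2^{-4^j}<+\infty$. There are at most $j/d_j$ gaps of length $g_j$. Therefore
$$\sum_\gamma|\gamma|^q\le\sum_jj\,\varepsilon_j^{3q-2}\,2^{(1-q)4^j},$$
which is finite for every $q>2/3$. ∎

## 6. THE LATTICE CASE

The conjecture is often stated for the scalar equation
$$\psi(x+1)+\psi(x-1)+[U(x)+V(x)]\,\psi(x)=z\psi(x),\qquad x=1,2,\dots,\tag{6.1}$$
with $\psi(0)=0$ and with $U$ real and bounded on $\mathbf Z$. In this section we prove both the positive and the negative result in that setting. The Weyl functions are now
$$m_x:=-u_+(x+1)/u_+(x),\qquad l_x:=u_-(x+1)/u_-(x).$$
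They are Herglotz and satisfy (2.3), and reflectionless is again defined by (2.4).

**Theorem 6.1** *Theorem 4.1 and Corollary 4.2 hold for (6.1), with $n=1$ and $V\in\ell^2$.*

PROOF: Propositions 2.1 and 2.2 and the bound $c\le\mu\le C$ on $\Omega$ carry over without change. We need only a substitute for (3.4) on $\Omega$, for $V$ of finite support.

For $w,\tilde w$ in the upper half plane put
$$y(\tilde w,w):=\frac{|\tilde w-w|^2}{4\operatorname{Im}\tilde w\operatorname{Im}w},\qquad \phi(\tilde w,w):=\log(1+y)=\log\frac{|\tilde w-\bar w|^2}{4\operatorname{Im}\tilde w\operatorname{Im}w}.$$
Then $\Phi_x=\phi(\tilde m_x,m_x)$ and $|s_x|^2=y/(1+y)$. The function $\phi$ is invariant under real Möbius maps. We have $m_{x-1}=-1/(m_x+z-U(x))$, and the same with $U+V$ for $\tilde m$. Hence
$$\Phi_{x-1}=\phi(\tilde m_x+i\eta,\,m_x+i\eta)+2\log|1-V(x)Z_\eta|,\qquad Z_\eta:=(\tilde m_x-\bar m_x+2i\eta)^{-1}.$$

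Adding $i\eta$ to both arguments multiplies $y$ by at most $\mu_x/(\mu_x+\eta)\le1-c\eta$. So the first term is at most $\Phi_x-c\eta|s_x|^2$.

The second term is at most $-2V\operatorname{Re}Z_\eta+CV^2$, because $|Z_\eta|\le1/\mu_x$. Here
$$\operatorname{Re}Z_\eta=\frac{\operatorname{Re}Z_0}{|1+2i\eta Z_0|^2},\qquad \operatorname{Re}Z_0=-\frac{\operatorname{Im}s_x}{2\mu_x},$$
so it is at most $\operatorname{Im}(W_xs_x)+C\eta|V||s_x|+CV^2$. We sum over $x$ and absorb the middle term to get
$$\Phi_0+c\eta\sum_{x\ge1}|s_x|^2\le\sum_{x\ge1}\operatorname{Im}(W_xs_x)+C\|V\|_2^2.$$
The extra term $C\|V\|_2^2$ does not affect the proof of (3.7), with sums in place of integrals. The arguments of Section 4 then apply as written. ∎

The next counterexample is explicit and does not use [26]. Its background consists of long periodic stretches, a type of potential considered by Molchanov [21].

**Theorem 6.2** *For every positive $h(x)\to+\infty$ there are sequences $U(x)\to0$ and $V(x)\to0$, with $V\in\ell^2$ and $|V(x)|\le h(x)/(1+x)$, such that $\Sigma_{ac}(U)=[-2,2]$ and $\Sigma_{ac}(U+V)=\emptyset$ for (6.1).*

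PROOF: Again assume that $h(x)\le\log(e+x)$. Let $\varepsilon_j:=4^{-j}$. Choose increasing integers $N_j$ such that $h(x)\ge264\,\varepsilon_j^{-4}$ for $x\ge N_j$.

Divide the positive integers into consecutive blocks, the $j$th consisting of $16\varepsilon_j^{-4}$ periods of length $N_j$. Let $U=\varepsilon_j$ at the last site of each period and $U=0$ elsewhere. Let $V=0$ on the first half of the block. Split the second half into $8\varepsilon_j^{-2}$ pieces of $\varepsilon_j^{-2}$ periods each, and put $V=r\varepsilon_j^2/N_j$ on the piece with index $r=0,\dots,8\varepsilon_j^{-2}-1$. The $j$th block ends before $x=32\varepsilon_j^{-4}N_j$. So on its second half, $(1+x)V\le264\,\varepsilon_j^{-4}\le h(x)$.

We first consider $U$ alone. Let $E=2\cos k$ with $0<k<\pi$. By the Borel–Cantelli lemma, for a.e. $k$ we have $|\sin N_jk|\ge\varepsilon_j^{1/2}$ for all large $j$. In a basis diagonalizing the free transfer matrix, the transfer matrix $T$ over one period belongs to $SU(1,1)$ and equals $\operatorname{diag}\{e^{iN_jk},e^{-iN_jk}\}+O(\varepsilon_j)$. Thus $\operatorname{tr}T=2\cos\alpha$ with $\alpha$ real and $|\sin\alpha|\ge c\,\varepsilon_j^{1/2}$.

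The off-diagonal entries of $T^p$ are those of $T$ multiplied by $\sin p\alpha/\sin\alpha$. Hence $\|T^p\|\le1+C\varepsilon_j^{1/2}$ for all $p$, and an incomplete period has norm one in this basis. Since $\sum_j\varepsilon_j^{1/2}<+\infty$, all solutions are bounded for a.e. $E\in(-2,2)$. By [19] this implies $\Sigma_{ac}(U)=[-2,2]$.

Now consider $U+V$. Let $\rho$ be the minimum of the spectral measure of the operator and that of the operator with its first site removed. These two measures have equivalent a.c. parts. The entries of the transfer matrix $T(x,0;E)$ are, up to sign, their orthonormal polynomials, so $\int\|T(x,0;E)\|^2d\rho\le4$. As in [19], the Cauchy–Schwarz inequality gives
$$\int\|T(x,y;E)\|\,d\rho(E)\le4\quad\text{for all }x,y.\tag{6.2}$$

On a piece where $V=v$, write $E-v=2\cos k$. The trace over one period is
$$2\cos N_jk-\varepsilon_j\frac{\sin N_jk}{\sin k}=\frac{2\cos(N_jk+\varphi)}{\cos\varphi},\qquad \varphi:=\arctan\frac{\varepsilon_j}{2\sin k}\ge\frac{\varepsilon_j}4.$$
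Let $E$ lie in a compact interval $J\subset(-2,2)$, and let $j$ be large. As $v$ runs through its values in the $j$th block, $N_jk+\varphi$ moves by more than $\pi$, in steps of size $O(\varepsilon_j^2)$. For some $v$ it therefore lies within $\varphi/2$ of $\pi\mathbf Z$.

For that $v$ the trace has modulus at least $2+c\varepsilon_j^2$, so the one-period matrix has an eigenvalue of modulus at least $e^{c\varepsilon_j}$. The transfer matrix across the piece then has norm at least $e^{c/\varepsilon_j}$. Applying (6.2) to each piece, we get
$$\rho(J)\le32\,\varepsilon_j^{-2}e^{-c/\varepsilon_j}\to0.$$
Thus there is no a.c. spectrum in $(-2,2)$. There is none outside $[-2,2]$ because $U+V\to0$. ∎

## 7. EXAMPLES

We finish with some backgrounds to which the positive results apply.

For almost periodic scalar potentials we use Kotani's theorem [17,24]: almost every potential in the hull is reflectionless on the set where the Lyapunov exponent vanishes. The same is then true for every potential in the hull, because (2.7) characterizes the reflectionless property and is preserved under locally uniform limits.

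**Example 7.1 (Periodic wires)** Let $U=\operatorname{diag}\{U_1,\dots,U_n\}$ with bounded periodic entries, whose periods need not agree. Let $S$ be the intersection of their spectra. Then $U$ is reflectionless on $S$, and (2.8) holds at every interior point of $S$. By Theorem 4.1, all $n$ channels stay open a.e. on $S$, for any square-integrable coupling $V$ and any vertex condition. For $n=1$ this recovers the preservation theorems of [10,14].

**Example 7.2 (Quasi-periodic wires)** Let $U(x)=\lambda f(\theta+x\alpha)$, where $f$ is real analytic on a torus, the frequency vector $\alpha$ is Diophantine, and $|\lambda|$ is sufficiently small. The Lyapunov exponent vanishes on $\sigma$ by Eliasson [11]. The gaps are labeled by nonzero integer vectors $r$, and Damanik and Goldstein [9] proved that $|\gamma_r|\le Ce^{-c|r|}$. Hence (2.9) holds. By Corollary 4.2, for every phase $\theta$ and every $n$, each selfadjoint matrix perturbation in $L^2$ leaves the a.c. part unchanged up to unitary equivalence.

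**Example 7.3 (The almost Mathieu operator)** In (6.1) take $U(x)=2\lambda\cos2\pi(\theta+x\alpha)$, with $0<\lambda<1$ and $\alpha$ Diophantine. The Lyapunov exponent vanishes on $\sigma$ [4], and the gap lengths decay exponentially in the gap label [20]. Theorem 6.1 gives
$$\Sigma_{ac}(U+V)=\sigma\quad\text{for every }\theta\text{ and every real }V\in\ell^2.$$
The corresponding statement on $\ell^2(\mathbf Z)$ follows by treating the two half lines separately.
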